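\documentclass[DIV=12,numbers=enddot,leqno]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newenvironment{numpar}[1]{\par\medskip\noindent\refstepcounter{thm}\textbf{\thethm. #1} ---}{\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Tt}{\mathcal T}
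\newcommand{\bN}{\mathbf N}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hab}{\mathrm{Hab}}
\newcommand{\Og}{\mathrm{Og}}
\newcommand{\mot}{\mathrm{mot}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title{The period conjecture for Habiro cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textbf{Abstract. --- }Habiro cohomology turns into de Rham cohomology when it is expanded at $q=1$. We determine all algebraic relations, over the Habiro ring, between the entries of this comparison matrix, for every smooth projective variety over $\Q$. For abelian varieties that satisfy the Mumford--Tate conjecture we deduce the analogue of Grothendieck's period conjecture: the transcendence degree is the dimension of the Mumford--Tate group, and the Galois group of the periods is the motivic Galois group over $\Q^{\mathrm{ab}}$. We also show that Habiro cohomology gives a Weil cohomology theory which cannot be defined over $\Q(q)$.
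\end{abstract}

\tableofcontents

\section{Introduction}

When two cohomology theories become isomorphic after an extension of scalars, the matrix of the isomorphism is an invariant of the variety. For Betti and de Rham cohomology its entries are the classical periods, and Grothendieck's period conjecture predicts that all algebraic relations between them come from algebraic cycles. For example, the four periods of an elliptic curve without complex multiplication should be algebraically independent; Chudnovsky's theorem gives two of them. In this article we'll put Habiro cohomology in the place of Betti cohomology, and we'll determine all relations.

\begin{numpar}{Habiro cohomology.}
Scholze asked whether some variant of $q$-de Rham cohomology \cite{Sch17,BS22} is defined over the Habiro ring. In dimension zero the answer is the Habiro ring of a number field \cite{GSWZ}. Wagner \cite{Wag24} singled out the $q$-Hodge complex as the candidate in higher dimensions. He computed its cohomology modulo $q^m-1$ in terms of $q$-de Rham--Witt complexes, and he found an obstruction to its functoriality. In \cite{Wag25} he got around this obstruction by inverting the primes up to the dimension, and constructed \emph{algebraic Habiro cohomology}.

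So the theory exists, and one would like to know what it remembers about a variety. Scholze \cite[\S1]{Sch17} compares the structure on $q$-de Rham cohomology to that of a shtuka. Over function fields, the period matrix of a $t$-motive is a generic point of a torsor under its motivic Galois group \cite{Pap08}. We'll prove a statement of this kind over $\Q$.
\end{numpar}

\begin{numpar}{Habiro periods.}
Fix an even integer $N\geqslant2$ and put
\[
\Hh_N:=\lim_{\gcd(m,N)=1}\Z\bigl[\tfrac1N,q\bigr]^\wedge_{(q^m-1)}\,.
\]
Taylor expansion at $q=1$ embeds $\Hh_N$ into $F:=\Q((q-1))$. Let $\Kk\subseteq F$ be its fraction field. For $X$ smooth and projective over $\Z[1/N]$, let $H^i_\Hab(X)$ denote Habiro cohomology with coefficients in $\Kk$; we'll give a direct definition in \S\ref{sec:realisation}. It is a Weil cohomology theory, and it comes with an isomorphism
\[
H^i_\Hab(X)\otimes_\Kk F\cong H^i_\dR(X_\Q)\otimes_\Q F\,.
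\]
The entries of its matrix $P$, in any bases over $\Kk$ and $\Q$, are the \emph{Habiro periods} of $H^i(X)$. For $H^2(\mathbb P^1)$ the period is $1/\log q$, so $\log q$ plays the role of $2\pi i$.
\end{numpar}

\begin{thm}[see Theorem~\ref{thm:abelian}]\label{thm:introAbelian}
Let $A$ be an abelian variety over $\Q$ with good reduction outside $N$, and let $P$ be the matrix of Habiro periods of $H^1(A)$. If the Mumford--Tate conjecture holds for $A$, then
\[
\trdeg_\Kk\Kk(P)=\dim\MT(A)\,.
\]
More precisely, $P$ is a generic point of a torsor under the motivic Galois group of $A$ over $\Q^{\mathrm{ab}}$.
\end{thm}

\begin{rem}
The Mumford--Tate conjecture is known in dimension at most $3$, for complex multiplication, in odd dimension when $\End(A_{\Qbar})=\Z$, and for products of such abelian varieties; see \cite{Pin98,Com19}. Weil restriction covers abelian varieties over number fields. Thus the four Habiro periods of an elliptic curve over $\Q$ without complex multiplication are algebraically independent over $\Kk$. If $\End(A_{\Qbar})=\Z$ and $g=\dim A$ is odd, the transcendence degree is $2g^2+g+1$. Note that $\Kk$ is uncountable.
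\end{rem}

\begin{numpar}{Arbitrary varieties.}
The space $D=H^i_\dR(X_\Q)$ carries a Hodge filtration and a crystalline Frobenius $\varphi_p$ on $D\otimes\Q_p$ for every $p\nmid N$. These data have a Tannaka group $G_\Og\subseteq\GL(D)$, in the spirit of Ogus \cite{DMOS}. Call a representation of $G_\Og$ \emph{constant} if its filtration is trivial and the $\varphi_p$ act on it by commuting rational matrices. Let $G_\Hab\subseteq G_\Og$ be the common kernel of the constant representations. Our main result is unconditional.
\end{numpar}

\begin{thm}[see Theorem~\ref{thm:main} and Proposition~\ref{prop:quotient}]\label{thm:introMain}
For every smooth projective $X$ over $\Z[1/N]$ and every $i$, the Zariski closure of $P$ over $\Kk$ is a $G_\Hab$-torsor. In particular, $\trdeg_\Kk\Kk(P)=\dim G_\Hab$. The quotient $G_\Og/G_\Hab$ is commutative, and it is the product of a finite and a unipotent group.
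\end{thm}

\begin{rem}
Ogus's conjecture, in its Tannakian form, predicts that $G_\Og$ is the motivic Galois group; compare \cite[\S7.4]{And04}. Theorem~\ref{thm:introMain} shows that this would imply the Habiro period conjecture for all pure motives. We don't prove Ogus's conjecture in general, and we can't remove the Mumford--Tate hypothesis from Theorem~\ref{thm:introAbelian}.

The point of Theorem~\ref{thm:introMain} is that one expansion, at $q=1$, sees all the $\varphi_p$ at once. A relation between periods gives a rational line $L_1$ in some tensor construction on $D$. The gluing conditions of the Habiro ring transport it to a \emph{rational} line $L_m$ at every root of unity $\zeta_m$, with $L_{pm}=\varphi_p^{-1}(L_m)$. Only constant representations can account for such a system of lines.
\end{rem}

In dimension zero, $G_\Hab$ is the commutator subgroup of a Galois group. This has a bearing on Scholze's question \cite[\S1]{Sch17} whether completions in $q$ are really necessary. For Habiro cohomology they are.

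\begin{thm}[see Theorem~\ref{thm:nogo}]
For sufficiently divisible $N$, there is no Weil cohomology theory with coefficients in $\Q(q)$ whose base change to $\Kk$ is Habiro cohomology.
\end{thm}

\begin{numpar}{Relation to earlier work.}
Our gluing condition is that of \cite[Definition~1.1]{GSWZ}, with Wach modules as coefficients. The link between Wach modules and $q$-de Rham cohomology goes back to \cite[\S6]{Sch17}. The passage from relations to invariant subspaces is the usual one in difference Galois theory, as in \cite{Pap08}. The new step is the determination of these subspaces in Proposition~\ref{prop:lines}.

The computation of $G_\Og$ for abelian varieties follows the strategy of Tang \cite{Tan18}. She deduces Ogus's conjecture from the Mumford--Tate conjecture when the $\ell$-adic monodromy group over $\Q$ is connected, using Bost's algebraicity theorem \cite{Bos01}. To do without connectedness we'll prove a variant of Bost's theorem. It combines the Chudnovskys' use of $p$-curvatures \cite{CC85} with extrapolation along one direction in a hyperplane, as in the method of Baker and Wüstholz \cite{Wus89}.
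\end{numpar}

\begin{numpar}{Notation and conventions.}
A positive integer is \emph{good} if it is prime to $N$; so good primes are odd. We put $h=\log q$, so that $F=\Q((h))$. Filtrations are finite, decreasing, exhaustive and separated. A filtration is \emph{trivial} if its only jump is $0$. For a filtered vector space $D$ over a field $k$ we put
\[
\Xi(D):=\sum_i h^{-i}\Fil^iD\otimes_kk[[h]]\subseteq D\otimes_kk((h))\,.
\]
For a $\Q$-vector space $D$ we write $D_p=D\otimes\Q_p$. The identity component of an algebraic group $G$ is $G^\circ$.
\end{numpar}

\begin{numpar}{Leitfaden.}
In \S\ref{sec:realisation} we'll construct Habiro cohomology as a tensor functor and compare it with Wagner's definition. The comparison in \S\ref{subsec:comparison} isn't used afterwards. Theorem~\ref{thm:introMain} is proved in \S\ref{sec:relations}. Abelian varieties are treated in \S\ref{sec:abelian} and descent to $\Q(q)$ in \S\ref{sec:nogo}; these two sections are independent of each other.
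\end{numpar}

\section{The Habiro realisation}\label{sec:realisation}

In this section we'll attach a $\Kk$-vector space to every filtered vector space with a suitable system of Frobenii. We need this generality in order to deal with subquotients of tensor powers of cohomology.

\subsection{Local preliminaries}

Fix a good prime $p$. Let $S=\Z_p[[\pi]]$ and $E=\Frac S$. Let $\Rr$ be the ring of power series in $\Q_p[[\pi]]$ that converge on the open unit disc, with $h=\log(1+\pi)$ inverted, and let $\Mm=\Frac\Rr$. A Frobenius $\varphi$ and the group $\Gamma=\Z_p^\times$ act by $\varphi(1+\pi)=(1+\pi)^p$ and $\gamma(1+\pi)=(1+\pi)^\gamma$. For $n\geqslant0$, Taylor expansion gives an injection
\[
\iota_n\colon\Rr\longrightarrow\Q_p(\zeta_{p^n})((h))\,,\qquad 1+\pi\longmapsto\zeta_{p^n}e^h\,.
\]

\begin{numpar}{Wach modules.}\label{par:Wach}
Let $(D_p,\varphi_p,\Fil)$ be a weakly admissible filtered $\varphi$-module over $\Q_p$. It comes from a crystalline representation $V$ by \cite{CF00}. Let $\varphi$ and $\gamma$ act on $D_p\otimes\Mm$ as $\varphi_p\otimes\varphi$ and $1\otimes\gamma$. We'll use the following facts about the Wach module of $V$. See \cite[\S\S II, III, V.2]{Ber04}, and also \cite{FL82,Wac97} for (d).
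\begin{enumerate}
\item It is a free, $\Gamma$-stable $S[1/p]$-submodule $\bN(D_p)\subseteq D_p\otimes\Rr$. A basis of it is a basis of $D_p\otimes\Rr$ and, via $\iota_0$, of $D_p[[\pi]]$. The functor $\bN$ is exact and compatible with tensor products and duals. The space $\bN_E(D_p):=\bN(D_p)\otimes E$ is $\varphi$-stable, and its base change to $\mathcal E=S[1/\pi]^\wedge_p[1/p]$ is the étale $(\varphi,\Gamma)$-module of $V$.
\item For $n\geqslant1$, the image of $\bN(D_p)$ under $\varphi_p^{-n}\otimes\iota_n$ spans the lattice $\Q_p(\zeta_{p^n})\otimes\Xi(D_p)$.
\item The Galois-stable lattices in $V$ give free, $\Gamma$-stable $S$-lattices in $\bN(D_p)$, the \emph{Wach lattices}. Tensor products of Wach lattices are Wach lattices. If the filtration is trivial, they are the modules $\Lambda\otimes S$ for lattices $\Lambda=\varphi_p(\Lambda)\subseteq D_p$.
\item A lattice $\Lambda\subseteq D_p$ is \emph{strongly divisible} if $\sum_ip^{-i}\varphi_p(\Lambda\cap\Fil^i)=\Lambda$. Among modules whose jumps lie in a fixed interval of length at most $p-2$, each strongly divisible lattice is the reduction modulo $\pi$ of a unique Wach lattice, functorially in $(D_p,\Lambda)$.
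\end{enumerate}
\end{numpar}

On Wach lattices, the passage from the $q$-de Rham complex to the $q$-Hodge complex is the following modification at $\pi=0$.

\begin{lem}\label{lem:lattice}
Let $\bN_p$ be a Wach lattice and put $M_p:=\{x\in\bN_p[1/\pi]\mid\iota_0(x)\in\Xi(D_p)\}$.
\begin{enumerate}
\item $M_p$ is a free $S$-module. For all $n\geqslant0$, its image under $\varphi_p^{-n}\otimes\iota_n$ spans $\Q_p(\zeta_{p^n})\otimes\Xi(D_p)$.
\item Let $(e_j)$ be a basis of $\bN_p/\pi\subseteq D_p$ adapted to the filtration, with jumps $r_j$. Let $\ell=\max r_j-\min r_j$. If $1\leqslant k\leqslant p-1-\ell$, then $M_p/\pi^k$ is the $S$-span of the $\pi^{-r_j}e_j$ in $\Xi(D_p)/\pi^k$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $a$ we have $\pi^a\bN_p\subseteq M_p\subseteq\pi^{-a}\bN_p$, and $\pi^{-a}\bN_p/M_p$ is $p$-torsion free. So $M_p$ has depth $2$, hence is free. The second assertion of (a) follows from \ref{par:Wach}(a) for $n=0$ and from \ref{par:Wach}(b) for $n\geqslant1$.

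For (b), let $\gamma$ be a primitive root modulo $p$. It acts on $\pi^i\bN_p/\pi^{i+1}\bN_p$ by the scalar $\gamma^i$, and these scalars are distinct modulo $p$ for $0\leqslant i\leqslant p-2$. So $e_j$ lifts to some $n_j\in\bN_p$ that is $\gamma$-invariant modulo $\pi^{p-1}$. The invariants of $D_p[[\pi]]/\pi^{p-1}$ are the constants, hence $n_j\equiv e_j$ modulo $\pi^{p-1}D_p[[\pi]]$. Thus
\[
\pi^{-r_j}n_j\equiv\pi^{-r_j}e_j\mod\pi^{p-1-\ell}\,\Xi(D_p)\,.
\]
So the $\pi^{-r_j}n_j$ form a basis of $\Xi(D_p)$ as well as of $\bN_p[1/\pi]$. Since $S[1/\pi]\cap\Q_p[[\pi]]=S$, they form a basis of $M_p$.
\end{proof}

\subsection{Construction and first properties}

\begin{defi}
An \emph{Ogus structure} is a finite-dimensional filtered $\Q$-vector space $D$ with an automorphism $\varphi_p$ of $D_p$ for each good prime $p$. We require that every $D_p$ is weakly admissible, and that a $\Z$-lattice $\Lambda\subseteq D$ gives a strongly divisible lattice $\Lambda\otimes\Z_p$ for almost all $p$.
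\end{defi}

The last condition doesn't depend on $\Lambda$. It is preserved by tensor products and duals, and it passes to weakly admissible subobjects by a comparison of determinants. So Ogus structures form a neutral Tannakian category over $\Q$. A subobject of $D$ is a subspace $W$ such that every $W_p$ is a weakly admissible subobject of $D_p$. If $X$ is smooth and projective over $\Z[1/N]$, then $H^i_\dR(X_\Q)$ is an Ogus structure, by the crystalline comparison theorem and \cite{Maz73}.

\begin{numpar}{Gluing.}\label{par:gluing}
For good $m$, we identify the completion of $\Q[q]$ at $\Phi_m(q)$ with $\Q(\zeta_m)[[h]]$ via $q=\zeta_me^h$. For a good prime $p\nmid m$, we put $\Z_p[\zeta_m]=\Z_p[q]/\Phi_m(q)$ and identify the completion of $\Z[q]$ at $(p,\Phi_m(q))$ with $\Z_p[\zeta_m]\otimes S$ via $q=\zeta_m(1+\pi)$. With $\zeta_{mp^n}=\zeta_m\zeta_{p^n}$, the map $\iota_n$ extends to a $\Z[q]$-linear injection
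\[
\iota_n\colon\Z_p[\zeta_m]\otimes\Rr\longrightarrow\bigl(\Q_p\otimes\Q(\zeta_{mp^n})\bigr)((h))\,.
\]
Let $D$ be an Ogus structure. Choose Wach lattices $\bN_p$ for all good $p$, such that $\bN_p/\pi=\Lambda\otimes\Z_p$ for almost all $p$. Let $M(D)$ be the set of families
\[
x=(x_m)_{m\text{ good}}\,,\qquad x_m\in\Q(\zeta_m)\otimes\Xi(D)\,,
\]
with the following property: for all good $m$ and all good primes $p\nmid m$ there is an element $x_{m,p}\in\Z_p[\zeta_m]\otimes\bN_p[1/\pi]$ such that
\begin{equation}\label{eq:glue}
\iota_n(x_{m,p})=\varphi_p^n(x_{mp^n})\qquad\text{for all }n\geqslant0\,.\tag{$*$}
\end{equation}
Here $\iota_n$ acts only on the coefficients and $\varphi_p$ acts only on $D_p$. The element $x_{m,p}$ is unique and lies in $\Z_p[\zeta_m]\otimes M_p$.
\end{numpar}

\begin{prop}\label{prop:patching}
Let $D$ be an Ogus structure.
\begin{enumerate}
\item For the unit object we have $M(\Q)=\Hh_N$.
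\item For every good $m$, the map $x\mapsto x_m$ is injective on $M(D)$.
\item Let $(d_m)$ be any family of positive integers. Consider those $x\in M(D)$ for which $x_{m,p}\in d_m(\Z_p[\zeta_m]\otimes M_p)$ for all $m$ and $p$. Their components $x_1$ span $D\otimes F$ over $F$.
\end{enumerate}
\end{prop}

\begin{proof}
As the $\iota_n$ are injective, \eqref{eq:glue} shows that $x_m=0$ if and only if $x_{pm}=0$, for all good $m$ and $p$. This proves (b).

Let $f=(q^n-1)^k$ with $n$ good, and consider the finite-dimensional $\Q$-vector space
\[
V_f=\bigoplus_{m\mid n}\Q(\zeta_m)\otimes\Xi(D)/h^k\,.
\]
Fix a good prime $p$. By Lemma~\ref{lem:lattice}(a) and the Chinese remainder theorem, the maps $\varphi_p^{-j}\otimes\iota_j$ for $0\leqslant j\leqslant v_p(n)$ identify
\[
L_{f,p}:=\bigoplus_{m\mid n,\ p\nmid m}d_m\cdot\bigl((\Z_p[\zeta_m]\otimes M_p)/f\bigr)
\]
with a $\Z_p$-lattice in $V_f\otimes\Q_p$. Choose a basis $(e_j)$ of $D$ adapted to the filtration. By Lemma~\ref{lem:lattice}(b), for almost all $p$ this lattice is spanned by the elements $\zeta_m^b(e^h-1)^{a-r_j}e_j$ with $m\mid n$, $b\in\Z$ and $0\leqslant a<k$. These lie in $V_f$ and don't depend on $p$. Hence $L_f:=V_f\cap\bigcap_pL_{f,p}$ is a $\Z[1/N]$-lattice in $V_f$ with $L_f\otimes\Z_p=L_{f,p}$ for every good $p$.

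For $f\mid f'$, the map $L_{f'}\to L_f$ is surjective, as it is so after tensoring with each of these $\Z_p$. The index set has a cofinal sequence, so $\lim_fL_f\to L_{q-1}$ is surjective. The module $\Z_p[\zeta_m]\otimes M_p$ is compact and $f$ tends to zero, so this module is the limit of its reductions modulo $f$. Therefore $\lim_fL_f$ is precisely the set of $x$ considered in (c). As $L_{q-1}$ spans $\Xi(D)/h$, we get (c). For $D=\Q$ and $d_m=1$ we have $L_f=\Z[1/N,q]/f$, which gives (a).
\end{proof}

In particular, $\Hh_N$ embeds into $F$, and $M(D)$ is an $\Hh_N$-module that embeds into $D\otimes F$ via $x\mapsto x_1$. Let $\psi$ be the automorphism $q\mapsto q^2$ of $F$. It sends $h$ to $2h$, so its fixed field is $\Q$. We let it act on $D\otimes F$ through the second factor.

\begin{defi}
The \emph{Habiro realisation} of $D$ is $\omega(D):=\Kk\cdot M(D)\subseteq D\otimes F$. For $X$ smooth and projective over $\Z[1/N]$ we put $H^i_\Hab(X):=\omega(H^i_\dR(X_\Q))$.
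\end{defi}

\begin{prop}\label{prop:fibre}
The space $\omega(D)$ is independent of the Wach lattices and stable under $\psi$, and $\omega(D)\otimes_\Kk F\to D\otimes F$ is an isomorphism. The functor $\omega$ is an exact tensor functor. Consequently, $H^*_\Hab$ is a Weil cohomology theory on smooth projective varieties over $\Q$ with good reduction outside $N$.
\end{prop}

\begin{proof}
By \ref{par:Wach}(d), a morphism of Ogus structures respects almost all of the chosen lattices, so a positive multiple of it respects all of them. This proves functoriality and independence of choices. By taking tensor products of Wach lattices we see that $\omega(D)\otimes_\Kk\omega(D')$ maps into $\omega(D\otimes D')$. In particular, the pairing between $\omega(D)$ and $\omega(D^\vee)$ takes values in $\omega(\Q)=\Kk$.

By Proposition~\ref{prop:patching}(c), $\omega(D^\vee)$ contains a basis of $D^\vee\otimes F$. Pairing with it shows $\dim_\Kk\omega(D)\leqslant\dim D$. Since $\omega(D)$ spans $D\otimes F$, we get the asserted isomorphism. Exactness and compatibility with tensor products can now be checked over $F$.

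The substitution $q\mapsto q^2$ acts compatibly on all rings in \ref{par:gluing}. On $\Rr$ it acts as $2\in\Gamma$, which preserves $\bN_p$. So it preserves $M(D)$ and $\Hh_N$, hence $\omega(D)$. Finally, pullbacks, cup products, traces and cycle classes in de Rham cohomology are morphisms of Ogus structures, with the usual Tate twists. Applying $\omega$ gives the last assertion.
\end{proof}

\begin{exm}
For $D=H^2_\dR(\mathbb P^1)$ we have $\varphi_p=p$ and $\bN_p=(\pi/h)S$. The family $x_m=1/(mh)$ satisfies \eqref{eq:glue}, so $\omega(D)=\Kk\cdot(\log q)^{-1}$. If $D=K$ is a number field unramified outside $N$, then \eqref{eq:glue} is the gluing condition of \cite[Definition~1.1]{GSWZ}. So $M(K)$ is the Habiro ring of $\Oo_K[1/N]$, restricted to roots of unity of good order.
\end{exm}

\subsection{Comparison with the Habiro--Hodge complex}\label{subsec:comparison}

Let $X$ be smooth and projective over $\Z[1/N]$. After enlarging $N$, we may assume that it is divisible by all primes up to $\dim X_\Q$ and that $H^*_\dR(X)$ is torsion free.

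\begin{numpar}{Wagner's construction.}\label{par:Wagner}
Let $C$ be the algebraic Habiro cohomology of $X$ from \cite{Wag25}, restricted to the direct factor $\Hh_N$ of its coefficient ring. Let $C_1$ be its $(q-1)$-completion, the $q$-Hodge cohomology of $X$. Write $\psi^m$ for $q\mapsto q^m$. The construction in \cite[\S\S3--4]{Wag25} follows the pattern of the fracture square in \cite[\S4.6]{Wag24}, and we use it in the following form.
\begin{enumerate}
\item $C$ is perfect, and $C_1$ agrees with $q$-de Rham cohomology after inverting $q-1$. The rational trivialisation of the latter identifies $H^i(C_1\otimes\Q[[h]])$ with $\Xi(H^i_\dR(X_\Q))$.
\item The base changes of $C$ to $\Q(\zeta_m)[[h]]$ and, for $p\nmid m$, to $\Z_p[\zeta_m]\otimes S$ are the base changes of $C_1$ along $\psi^m$.
\item Along $\Phi_{mp^n}(q)$, the rational piece is glued to the $p$-adic piece by the $n$th iterate of the relative Frobenius of the $p$-completed $q$-de Rham complex.
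\end{enumerate}
We also use the $\Gamma$-action on the $p$-completed $q$-de Rham complex, for which the rational trivialisation is equivariant. Both come from its prismatic description \cite[\S16]{BS22}.
\end{numpar}

\begin{prop}
Expansion at $q=1$ identifies $H^i(C)\otimes_{\Hh_N}\Kk$ with $H^i_\Hab(X)$.
\end{prop}

\begin{proof}
Let $D=H^i_\dR(X_\Q)$ and let $\bN_p$ be the $i$th $p$-completed $q$-de Rham cohomology group. It is free over $S$, with reduction $H^i_\dR(X)\otimes\Z_p$ modulo $\pi$. Its Frobenius is an isomorphism after linearising and inverting $\Phi_p(q)$, and $\Gamma$ acts trivially modulo $\pi$. So it is a Wach lattice for $(D_p,\varphi_p)$ with some filtration. Comparing \ref{par:Wach}(b) with \ref{par:Wagner} shows that this is the Hodge filtration.

By \ref{par:Wagner}(a) and (b), a class in $H^i(C)$ gives elements $x_m$ and $x_{m,p}$ as in \ref{par:gluing}. By \ref{par:Wagner}(c) they satisfy \eqref{eq:glue}. So $H^i(C)$ maps into $M(D)$. Since $C$ is perfect, the resulting map $H^i(C)\otimes\Kk\to\omega(D)$ becomes an isomorphism over $F$. Hence it is an isomorphism.
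\end{proof}

\section{Algebraic relations between Habiro periods}\label{sec:relations}

Fix an Ogus structure $D$. Let $\langle D\rangle$ be the Tannakian category it generates and $G_\Og\subseteq\GL(D)$ its Tannaka group. A \emph{period matrix} is an element $P\in\GL(D)(F)$ with $\omega(D)=P\cdot(D\otimes\Kk)$.

\begin{defi}
An Ogus structure $C$ is \emph{constant} if its filtration is trivial and the $\varphi_p$ come from pairwise commuting $\Q$-linear automorphisms of $C$. Constant objects are stable under sums, tensor products, duals and subquotients. We let $G_\Hab\subseteq G_\Og$ be the normal subgroup that acts trivially on all constant objects of $\langle D\rangle$.
\end{defi}

\begin{thm}\label{thm:main}
The Zariski closure of $P$ in $\GL(D)_\Kk$ is a torsor under $G_\Hab$, acting by left multiplication. In other words, a polynomial over $\Kk$ vanishes at $P$ if and only if it vanishes on $G_\Hab\cdot P$.
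\end{thm}

By Proposition~\ref{prop:fibre}, $P$ solves a Mahler equation $P(q^2)=P(q)B(q)$ with $B\in\GL(D)(\Kk)$. The theorem says that $G_\Hab$ is its difference Galois group.

\begin{numpar}{Plan of the proof.}
Let $D'\in\langle D\rangle$. Call a $\Q$-subspace $U\subseteq D'$ a \emph{Habiro subspace} if $U\otimes F$ is spanned by elements of $\omega(D')$. We'll show in \S\ref{subsec:global} that Habiro subspaces are stable under $G_\Hab$. This needs a $p$-adic statement, which is proved in \S\ref{subsec:local}. In \S\ref{subsec:proof} we'll see that the relations between the periods form a Habiro subspace, and deduce the theorem.
\end{numpar}

\subsection{Invariant lines I: The local case}\label{subsec:local}

Fix a good prime $p$. Let $G_p\subseteq G_\Og\otimes\Q_p$ be the Tannaka group of the weakly admissible module $D_p$. It contains $\varphi_p$. Let $I_p\subseteq G_p$ be the normal subgroup that acts trivially on all objects with trivial filtration. Such objects have slope zero, so their subobjects are just the $\varphi_p$-stable subspaces. Hence $\varphi_p$ generates a Zariski dense subgroup of $G_p/I_p$.

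Let $D'_p$ be a representation of $G_p$. We call a $\Q_p$-subspace $W\subseteq D'_p$ \emph{bounded} if $W\otimes\Mm$ is spanned by elements of $\bN_E(D'_p)$. If $W$ is bounded, so is $\varphi_p(W)$. Sums of bounded subspaces are bounded.

\begin{lem}\label{lem:local}
\leavevmode
\begin{enumerate}
\item A bounded $\varphi_p$-stable subspace $W$ is a weakly admissible subobject, and $\bN_E(W)=(W\otimes\Mm)\cap\bN_E(D'_p)$.
\item A bounded line $L$ is stable under $I_p$.
\end{enumerate}
\end{lem}

\begin{proof}
The intersection in (a) is stable under $\varphi$ and $\Gamma$. Its base change to $\mathcal E$ is a submodule of an étale $(\varphi,\Gamma)$-module, so it is étale and corresponds to a subrepresentation. This subrepresentation is crystalline, so it corresponds to a weakly admissible subobject $W'\subseteq D'_p$. By \ref{par:Wach}(a), the intersection equals $\bN_E(W')$. Extending scalars to $\Mm$ gives $W=W'$.

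For (b), let $W=L\oplus\varphi_pL\oplus\dots\oplus\varphi_p^{d-1}L$ be the $\varphi_p$-stable subspace generated by $L$. By (a) it is a subobject. Let $e\in\End(W)$ be the projection onto the first summand. All summands are bounded, so $e$ preserves $\bN_E(W)$. That is, $e\in\bN_E(\End W)$.

Let $U\subseteq\End(W)$ be the $\Q_p$-span of $e$ and its images under the powers of Frobenius. Then $U\subseteq\bN_E(\End W)$. By (a), $U$ is a subobject with $\bN_E(U)=U\otimes E$. So a basis of $\bN(U)$ differs from a basis of $U$ by an invertible matrix over $E$. Nonzero elements of $E$ have only finitely many zeros and poles on the open unit disc. For large $n$, \ref{par:Wach}(b) therefore gives $\Xi(U)=U[[h]]$. Thus $U$ has trivial filtration. Hence $I_p$ fixes $e$ and preserves its image $L$.
\end{proof}

\subsection{Invariant lines II: The global case}\label{subsec:global}

\begin{prop}\label{prop:lines}
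Every Habiro subspace of an object $D'\in\langle D\rangle$ is stable under $G_\Hab$.
\end{prop}

\begin{proof}
By passing to an exterior power, we may assume that the subspace is a line $L_1$. After clearing denominators, we find a nonzero $x\in M(D')$ with $x_1\in L_1\otimes F$. By Proposition~\ref{prop:patching}(b), all $x_m$ are nonzero.

\emph{Step~1. For every good $m$ there is a line $L_m\subseteq D'$ with $x_m\in L_m\otimes\Q(\zeta_m)((h))$. For all good $m$ and $p$ we have}
\[
L_{pm}\otimes\Q_p=\varphi_p^{-1}(L_m\otimes\Q_p)\,.
\]
Suppose that $L_m$ exists, and write $m=m'p^n$ with $p\nmid m'$. By \eqref{eq:glue}, the image of $\iota_n(x_{m',p})$ modulo the line $\varphi_p^n(L_m\otimes\Q_p)$ vanishes. Since $\iota_n$ is injective, the same holds for $x_{m',p}$ itself. By \eqref{eq:glue} for $n+1$, the element $x_{pm}$ vanishes modulo $\varphi_p^{-1}(L_m\otimes\Q_p)$. Now expand $x_{pm}$ in powers of $h$ and in a $\Q$-basis of $\Q(\zeta_{pm})$. The coefficients are vectors in $D'$, not all zero, and they lie on this $\Q_p$-line. So the line is rational. Step~1 follows by induction.

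\emph{Step~2. All $L_m\otimes\Q_p$ are stable under $I_p$, and $W:=\sum_mL_m$ is a subobject of $D'$.}

Suppose first that $p\nmid m$. We've just seen that $x_{m,p}$ lies in $L_m\otimes\Z_p[\zeta_m]\otimes\Rr$. One of its components in a $\Z_p$-basis of $\Z_p[\zeta_m]$ is a nonzero element of $(L_m\otimes\Rr)\cap\bN_p[1/\pi]$. So $L_m\otimes\Q_p$ is bounded, and it is $I_p$-stable by Lemma~\ref{lem:local}(b). Since $\varphi_p$ normalises $I_p$, Step~1 gives the same for all $m$. Thus $W_p$ is stable under $I_p$ and $\varphi_p$, hence under $G_p$.

\emph{Step~3. Construction of a constant object.}

Let $B\subseteq\End(W)$ be the algebra of endomorphisms that map each $L_m$ into itself, and let $C$ be its commutant. Both are defined by linear conditions, so their formation commutes with extension of scalars. As the $L_m$ span $W$, the algebra $B$ is simultaneously diagonalisable. Hence the commutant of $C$ is $B$. By Step~2, $I_p$ acts on $W_p$ through the units of $B$, so it acts trivially on $C_p$.

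Next consider the $\Q$-vector space
\[
T^{(p)}=\{t\in\End(W)\mid t(L_m)\subseteq L_{pm}\text{ for all }m\}\,.
\]
By Step~1 we have $T^{(p)}\otimes\Q_p=\varphi_p^{-1}B_p$. So the determinant doesn't vanish identically on $T^{(p)}$, and we can choose an invertible $t_p\in T^{(p)}$. We have $t_p^{-1}Bt_p\subseteq B$, so $t_p$ normalises $B$ and $C$. Moreover $t_p\in\varphi_p^{-1}B_p^\times$. So on $C_p$, conjugation by $\varphi_p^{-1}$ agrees with conjugation by the rational matrix $t_p$. In particular, $C$ is a subobject of $\End(W)$ with trivial filtration.

If $\ell$ is another good prime, both $t_pt_\ell$ and $t_\ell t_p$ map each $L_m$ onto $L_{p\ell m}$. So they differ by an element of $B^\times$ and induce the same automorphism of $C$. This proves that $C$ is constant.

It follows that the action of $G_\Hab$ on $W$ commutes with $C$. So $G_\Hab$ acts through the units of $B$, and it preserves $L_1$.
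\end{proof}

\subsection{Proof of the main result}\label{subsec:proof}

\begin{lem}\label{lem:constant}
If $C$ is constant, then $\omega(C)=C\otimes\Kk$ inside $C\otimes F$.
\end{lem}

\begin{proof}
Let $c\in C$ and put $c_m=\prod_p\varphi_p^{-v_p(m)}(c)\in C$. By \ref{par:Wach}(c), we can choose positive integers $d_m$ such that $d_mc_m\in\bN_p$ for all good $p$. Proposition~\ref{prop:patching}(c) provides a nonzero $g\in\Hh_N$ such that $g_{m,p}$ is divisible by $d_m$ for all $m$ and $p$. Then $x_m=g_mc_m$ and $x_{m,p}=g_{m,p}c_m$ satisfy \eqref{eq:glue}. So $gc\in M(C)$ and $c\in\omega(C)$. We conclude by comparing dimensions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Tt$ be the $\Kk$-scheme of tensor isomorphisms on $\langle D\rangle$ from $\omega$ to the forgetful functor that restrict to the identification of Lemma~\ref{lem:constant} on constant objects. Via the basis of $\omega(D)$ given by $P$, it is a closed subscheme of $\GL(D)_\Kk$. The isomorphisms of Proposition~\ref{prop:fibre} form an $F$-point of $\Tt$, and this point is $P$. So $\Tt$ is a $G_\Hab$-torsor and $\Tt_F=G_{\Hab,F}\cdot P$. It remains to show that every polynomial over $\Kk$ that vanishes at $P$ vanishes on $\Tt$.

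Let $R_d$ be the space of polynomial functions $u(Y)$ of degree at most $d$ on $\End(D)$. The group $\GL(D)$ acts by $(gu)(Y)=u(Yg)$. As a representation, $R_d$ is a sum of symmetric powers of $D^{\oplus\dim D}$. So $R_d\in\langle D\rangle$, and Proposition~\ref{prop:fibre} gives
\[
\omega(R_d)=\{f(YP)\mid f\in R_d\otimes\Kk\}\,.
\]
The polynomials $f$ with $f(P)=0$ correspond to the subspace $J=\{u\in\omega(R_d)\mid u(1)=0\}$, which is stable under $\psi$. So the $F$-span of $J$ is $\psi$-stable, and its reduced echelon basis is fixed by $\psi$. Since $F^\psi=\Q$, this span has the form $U\otimes F$ for a subspace $U\subseteq R_d$.

By construction $U$ is a Habiro subspace, and its elements vanish at $1$. By Proposition~\ref{prop:lines} it is stable under $G_\Hab$, so its elements vanish on all of $G_\Hab$. Hence $f(P)=0$ implies that $f(YP)$ vanishes on $G_{\Hab,F}$, as required.
\end{proof}

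\begin{prop}\label{prop:quotient}
Let $D=H^i_\dR(X_\Q)$ for $X$ smooth and projective over $\Z[1/N]$. Then $G_\Og/G_\Hab$ is commutative, and it is the product of a finite and a unipotent group. In particular, it is finite if $G_\Og$ is reductive.
\end{prop}

\begin{proof}
Let $C$ be a faithful representation of the quotient. It is constant, and the quotient is the Zariski closure of the commutative group generated by the $\varphi_p\in\GL(C)(\Q)$. Let $\alpha$ be an eigenvalue of $\varphi_p$ on $C$. It is a product of integer powers of eigenvalues on $D_p$. By the Weil conjectures and \cite{KM74}, it is a unit away from $p$ and all its complex absolute values are equal. All conjugates of $\alpha$ are eigenvalues of the rational matrix $\varphi_p$, and $C_p$ has slope zero. So $\alpha$ is a unit above $p$ too. By Kronecker's theorem it is a root of unity. The semisimple parts of the $\varphi_p$ thus generate a commutative torsion subgroup of $\GL(C)(\Q)$, and such a group is finite.
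\end{proof}

\begin{exm}[Artin motives]\label{exm:Artin}
Let $K/\Q$ be Galois and unramified outside $N$, with group $\Delta$. A rational representation $V$ of $\Delta$ gives an Ogus structure $D(V)=(V\otimes K)^\Delta$. For $\mathfrak p\mid p$, the isomorphism $D(V)\otimes K_{\mathfrak p}\cong V\otimes K_{\mathfrak p}$ turns $\varphi_p$ into $\Frob_{\mathfrak p}^{-1}\otimes1$. By Chebotarev's theorem, $G_\Og\otimes K$ is therefore the full image of $\Delta$ in $\GL(V)$. For the same reason, $D(V)$ is constant if and only if this image is commutative. So for $D=K$, the group $G_\Hab$ is a form of the commutator subgroup $[\Delta,\Delta]$.
\end{exm}

\section{Habiro periods of abelian varieties}\label{sec:abelian}

Let $A$ be an abelian variety over $\Q$ with good reduction outside $N$, and let $D=H^1_\dR(A)$. Let $G_\mot\subseteq\GL(D)$ be the motivic Galois group of $A$ for absolute Hodge cycles. Its identity component is a form of $\MT(A)$, and the representations of its component group are Artin motives \cite[I, Theorem~2.11; II, \S6]{DMOS}. The preimage in $G_\mot$ of the commutator subgroup of $\pi_0(G_\mot)$ is what we call the motivic Galois group of $A$ over $\Q^{\mathrm{ab}}$.

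Hodge cycles are compatible with the $p$-adic comparison isomorphisms \cite{Bla94}, so $G_\Og\subseteq G_\mot$. By Example~\ref{exm:Artin}, $G_\Og$ surjects onto $\pi_0(G_\mot)$. Our goal in this section is the following result.

\begin{thm}\label{thm:abelian}
\leavevmode
\begin{enumerate}
\item We have $G_\Hab^\circ=G_\Og^\circ$. This group is reductive, and its commutant in $\End(D)\otimes\Qbar$ is the span of $\End(A_{\Qbar})$.
\item If the Mumford--Tate conjecture holds for $A$, then $G_\Hab$ is the motivic Galois group of $A$ over $\Q^{\mathrm{ab}}$, and $\trdeg_\Kk\Kk(P)=\dim\MT(A)$.
\end{enumerate}
\end{thm}

Part (a) is unconditional. For example, together with Theorem~\ref{thm:main} it shows that the $4(\dim A)^2$ Habiro periods are linearly independent over $\Kk$ whenever $\End(A_{\Qbar})=\Z$.

\subsection{A transcendence argument}

We regard elements of a Lie algebra as invariant derivations. In characteristic $p$, the $p$th power of an invariant derivation is again one.

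\begin{prop}\label{prop:transcendence}
Let $G$ be a connected commutative algebraic group over a number field $K$. Let $\eta$ be a nonzero linear form on $\Lie G$ and let $\partial\in\ker\eta$. Suppose that $\eta(\partial^p)=0$ modulo $\mathfrak p$ for almost all primes $\mathfrak p$ of $K$, where $p$ is the residue characteristic. Then there is a connected algebraic subgroup $H\subseteq G$ with $\partial\in\Lie H\subseteq\ker\eta$.
\end{prop}

\begin{proof}
The largest connected subgroup of $G_{\Qbar}$ whose Lie algebra lies in $\ker\eta$ is defined over $K$. After dividing by it we may assume that it is trivial, and we must show $\partial=0$. Suppose not. Let $n=\dim G\geqslant2$ and complete $\partial_1=\partial$ to a basis $\partial_1,\dots,\partial_{n-1}$ of $\ker\eta$. We write multi-indices as $\beta=(a,b)$ with $a\in\Z_{\geqslant0}$ and $b\in\Z_{\geqslant0}^{n-2}$.

By \cite{Ser79}, there is a projective embedding of $G$ such that, at every archimedean place, the exponential map is given by entire functions $\theta_i$ with $\log|\theta_i(z)|\leqslant O(1+|z|^2)$. We may assume $\theta_0(0)\neq0$. Let $x_i$ be the corresponding affine coordinates near the origin $0\in G$. Let $T$ be a large integer and put
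\[
\lambda=\log T\,,\qquad\rho=T^{1/(4n)}\,,\qquad d=\bigl\lceil(\lambda^2T^{n-1})^{1/n}\bigr\rceil\,,\qquad w(a,b)=\frac a\rho+|b|\,.
\]
All implied constants below, as well as the integer $c\geqslant2$, are independent of $T$.

\emph{Step~1. The auxiliary function.} The $\partial_i$ preserve a finitely generated $K$-algebra of functions regular at $0$ that contains the $x_i$. So for a monomial $\mu$ of degree at most $d$, the number $c^{d+|\beta|}\partial^\beta\mu(0)$ is an algebraic integer whose conjugates are bounded by $|\beta|!\,e^{O(d+|\beta|)}$. There are at least $d^n/c$ such monomials that are linearly independent on $G$. We impose the $O(\lambda T^{n-1})$ linear conditions
\[
\partial^{(a,b)}f(0)=0\qquad\text{for }a\leqslant\lambda T\text{ and }|b|\leqslant T\,.
\]
The ratio of conditions to unknowns is $O(1/\lambda)$. By Siegel's lemma there is a solution $f\neq0$ which is a $\Z$-linear combination of these monomials, with coefficients bounded by $e^{O(T\log T)}$.

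\emph{Step~2. We have $\partial^\beta f(0)=0$ whenever $w(\beta)\leqslant T$.} Otherwise choose $\beta=(a,b)$ of minimal weight such that $\xi:=\partial^\beta f(0)\neq0$. Then $|b|\leqslant T$, so $a>T\log T$ by Step~1.

Let $\mathfrak p$ lie over a prime $p>\rho$. As $T$ is large, $p$ is unramified in $K$ and all our data extend to a smooth model over $\Oo_{K,\mathfrak p}$. By assumption, $\partial_1^p$ agrees modulo $\mathfrak p$ with an integral linear combination $\delta$ of $\partial_1,\dots,\partial_{n-1}$. So $\partial_1^p-\delta$ sends integral functions to multiples of $p$. With $k=\lfloor a/p\rfloor$, the number
\[
(\partial_1^p-\delta)^k\,\partial^{(a-pk,\,b)}f(0)
\]
is therefore divisible by $p^k$. It equals $\xi$, because $p/\rho>1$ and so all other terms in its expansion have smaller weight. Hence the nonzero algebraic integer $c^{d+|\beta|}\xi$ is divisible by $\prod_{p>\rho}p^{\lfloor a/p\rfloor}$. By Mertens' theorem, at some archimedean place
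\[
\log|\xi|\geqslant a\log(a/\rho)-O(a)\,.
\]
At this place, consider the entire function $\Theta(z)=\theta_0(z)^df(\exp z)$ on $\ker\eta$. By minimality of $\beta$ we have $\partial^\beta\Theta(0)=\theta_0(0)^d\xi$. On the polydisc of radius $R=\sqrt{a/d}\geqslant1$ we have $\log|\Theta|\leqslant O(a)$. Also $\log b!\leqslant T\log T\leqslant a$. Cauchy's inequality gives
\[
\log|\xi|\leqslant\log a!-a\log R+O(a)\leqslant\tfrac a2\log(ad)+O(a)\,.
\]
The two bounds yield $a=O(\rho^2d)=O(\lambda^{2/n}T^{1-1/(2n)})$. For large $T$ this contradicts $a>T$.

\emph{Step~3. The zero estimate.} We follow the usual argument \cite{Phi86,Wus89}. Let $\Oo$ be the local ring of $G_{\Qbar}$ at $0$. For $0\leqslant j\leqslant n$, let $I_j\subseteq\Oo$ be generated by the $\partial^\beta f$ with $w(\beta)\leqslant jT/n$. These ideals are nonzero, and proper by Step~2.

Near $(0,0)$ we can write $x_i(y+z)=u_i(y,z)/u_0(y,z)$ with polynomials $u_i$ in the coordinates and $u_0(0,0)\neq0$. By the Leibniz rule, $I_j$ is also generated by the functions $\partial_z^\beta(u_0(y,z)^df(y+z))|_{z=0}$ for the same $\beta$. These are polynomials of degree $O(d)$. So by Bézout's inequality, every minimal prime $\mathfrak q$ of $I_j$ of height $s$ satisfies
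\begin{equation}\label{eq:Bezout}
\operatorname{length}(\Oo_{\mathfrak q}/I_j\Oo_{\mathfrak q})=O(d^s)\,.\tag{$**$}
\end{equation}
Suppose that such a $\mathfrak q$ is not maximal and contains $I_{j+1}$. It defines a subvariety $Z\ni0$ of positive dimension. The invariant differential form $\eta$ doesn't vanish identically on $Z$. Indeed, otherwise it would vanish on the subgroup generated by $Z$, which is dominated by a product of copies of $\pm Z$. So the $\partial_i$ span the normal space of $Z$ at its generic point. All derivatives of order at most $T/n$ of elements of $I_j$ along the $\partial_i$ lie in $I_{j+1}\subseteq\mathfrak q$. Looking at leading forms, we get $I_j\subseteq\mathfrak q^{\lceil T/n\rceil}\Oo_{\mathfrak q}$. So the length in \eqref{eq:Bezout} is at least $(T/n)^s/s!$. This is impossible, because $s\geqslant1$ and $d=o(T)$.

Hence $\dim\Oo/I_j$ drops at each step until it is zero. So $\Oo/I_{n-1}$ has finite length, which is $O(d^n)=O(\lambda^2T^{n-1})$ by \eqref{eq:Bezout}. But by Step~2, the linearly independent functionals $g\mapsto\partial^\beta g(0)$ with $w(\beta)\leqslant T/n$ vanish on $I_{n-1}$. Their number is at least a positive constant times $\rho T^{n-1}$. For large $T$ this is the desired contradiction.
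\end{proof}

\subsection{The enveloping algebra}

Let $\Aa\subseteq\Cc\subseteq\End(D)$ be the linear spans of $G_\Og^\circ$ and $G_\mot^\circ$. Both are subalgebras. The algebra $\Cc$ is semisimple, and $\Cc\otimes\Qbar$ is the commutant of $\End(A_{\Qbar})$.

\begin{prop}\label{prop:enveloping}
We have $\Aa=\Cc$.
\end{prop}

\begin{proof}
Let $K=\Q(A[3])$, and call a good prime $p\neq3$ \emph{split} if it splits completely in $K$. For such $p$, the eigenvalues of $\varphi_p$ are congruent to $1$ modulo $3$, by comparison with the $3$-adic Tate module. So they generate a torsion-free group. Hence the Zariski closure of the group generated by $\varphi_p$ is connected, and $\varphi_p\in G_\Og^\circ(\Q_p)$. Let $\Sigma\subseteq\Aa$ be the smallest $\Q$-subspace such that $1\in\Sigma$ and $\varphi_p\in\Sigma\otimes\Q_p$ for all split $p$.

\emph{Step~1. The space $\Sigma$ contains every $g\in\Cc$ with $g(\Fil^1D)=0$.}

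Let $\nu$ be a nonzero linear form on $\End(D)$ that vanishes on $\Sigma$. We must show $\nu(g)=0$. Write $\nu(t)=\eta_0(t\partial_0)$ for a vector $\partial_0\in D^r$ and a linear form $\eta_0$ on $D^r$, where $t\in\End(D)$ acts diagonally. Let $(\alpha_i)$ and $(\alpha_i^*)$ be bases of $K$ that are dual under the trace form. Then $\sum_i\alpha_i^*\sigma(\alpha_i)$ is $1$ for $\sigma=1$ and $0$ for all other $\sigma\in\Gal(K/\Q)$.

Let $A^\natural$ be the universal vector extension of $A^\vee$. Then $\Lie A^\natural=D$, and modulo $p$ the $p$th power map is induced by $\varphi_p$; see \cite[\S2.3]{Tan18}. On $G=(A^\natural_K)^{r[K:\Q]}$ consider
\[
\partial=(\alpha_i\partial_0)_i\qquad\text{and}\qquad\eta=(\alpha_i^*\eta_0)_i\,.
\]
We have $\eta(t\partial)=\nu(t)$ for all $t$. In particular, $\eta(\partial)=0$. For almost all $\mathfrak p$,
\[
\eta(\partial^p)\equiv\Bigl(\sum_i\alpha_i^*\Frob_{\mathfrak p}(\alpha_i)\Bigr)\nu(\varphi_p)\mod\mathfrak p\,.
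\]
The second factor vanishes if $p$ is split, and the first one vanishes if it isn't. So Proposition~\ref{prop:transcendence} provides a connected subgroup $H$ with $\partial\in\Lie H\subseteq\ker\eta$.

Let $B$ be the image of $H$ in the abelian quotient of $G$, and let $G_B\subseteq G$ be the preimage of $B$. The universal vector extension of $B$ maps to $G_B$. It has no nontrivial affine quotient, and $G_B/H$ is a vector group. So it maps into $H$. Let $\mathfrak b\subseteq\Lie H$ be the image of its Lie algebra. By Poincaré reducibility, $\mathfrak b$ is the image of an endomorphism of a power of $A^\vee_K$, so it is stable under $\Cc$. Since $\Lie G_B=\mathfrak b+\Fil^1$, we get $g\partial\in\mathfrak b\subseteq\ker\eta$. Hence $\nu(g)=0$.

\emph{Step~2. The algebra $\Aa$ contains the stabiliser of $\Fil^1D$ in $\Cc$.}

Both groups act by similitudes for a polarisation, so $\Aa$ and $\Cc$ are stable under adjoints. The subspace $\Fil^1D$ is Lagrangian. By Step~1, $\Aa$ therefore also contains every $g\in\Cc$ with image in $\Fil^1D$. Now decompose $D\otimes\Qbar$ under $\End(A_{\Qbar})\otimes\Qbar$, with simple modules $X_\tau$:
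\[
D\otimes\Qbar=\bigoplus_\tau X_\tau\otimes Y_\tau\,,\qquad\Fil^1D\otimes\Qbar=\bigoplus_\tau X_\tau\otimes Y_\tau^1\,,\qquad\Cc\otimes\Qbar=\prod_\tau\End(Y_\tau)\,.
\]
An endomorphism of $Y_\tau$ that preserves $Y_\tau^1$ is the sum of one that kills $Y_\tau^1$ and one with image in $Y_\tau^1$. This proves Step~2.

\emph{Step~3. Conclusion.}

By Step~2 we have $\Aa\otimes\Qbar=\prod_\tau\Aa_\tau$, where $\Aa_\tau$ is either $\End(Y_\tau)$ or the stabiliser of $Y_\tau^1$. Let $e$ be the sum of the central idempotents for which $\Aa_\tau\neq\End(Y_\tau)$. It is the unit of the two-sided ideal of $\Cc$ generated by the radical of $\Aa$. So $e$ is rational and commutes with $G_\Og$, which normalises both algebras. It also commutes with $G_\mot^\circ$. Since $G_\Og$ surjects onto $\pi_0(G_\mot)$, it commutes with $G_\mot$. So $e$ cuts out an isogeny factor $A'$ of $A$.

Let $p$ be split. Then $\varphi_p\in\Aa\otimes\Q_p$ preserves the Hodge filtration of $eD_p=H^1_\dR(A')\otimes\Q_p$. By \cite[Theorem~3.15]{BO83}, a nonzero multiple of the Frobenius endomorphism of $A'$ modulo $p$ lifts to characteristic zero. So $e\varphi_p$ commutes with $\Cc$. It follows that $e\Sigma$ lies in the centre of $\Cc$. But if $\tau$ occurs in $e$, then by Step~1 the space $e\Sigma\otimes\Qbar$ contains $\Hom(Y_\tau/Y_\tau^1,Y_\tau^1)$. This is nonzero and consists of nilpotent elements, so it isn't central. Hence $e=0$.
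\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
By Proposition~\ref{prop:enveloping}, $G_\Og^\circ$ acts semisimply on $D$ and has the same commutant as $G_\mot^\circ$. So it is reductive, and (a) follows from Proposition~\ref{prop:quotient}.

Assume the Mumford--Tate conjecture. By Serre's theorem on Frobenius tori \cite[\S3]{Chi92}, there is a good prime $p$ such that the eigenvalues of $\varphi_p$ generate a group whose rank is the rank of the $\ell$-adic monodromy group. So $G_\Og^\circ$ contains a maximal torus of $G_\mot^\circ$. By the theorem of Borel and de Siebenthal, a connected reductive subgroup of maximal rank is the connected centraliser of its centre. The centre of $G_\Og^\circ$ commutes with $\Aa=\Cc$, hence with $G_\mot^\circ$. Therefore $G_\Og^\circ=G_\mot^\circ$, and so $G_\Og=G_\mot$.

By (a), constant objects are representations of $\pi_0(G_\mot)$. By Example~\ref{exm:Artin}, they are precisely those with commutative image. This identifies $G_\Hab$, and Theorem~\ref{thm:main} gives the transcendence degree.
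\end{proof}

\section{A no-go result for descent to rational functions}\label{sec:nogo}

We finish by showing that Habiro cohomology has no model over $\Q(q)$. The obstruction already appears in dimension zero, for example for a number field with Galois group $S_4$.

\begin{thm}\label{thm:nogo}
Let $K/\Q$ be Galois and unramified outside $N$, with group $\Delta$. If $[\Delta,\Delta]$ is not cyclic, then the $\Kk$-algebra $H^0_\Hab(\Spec\Oo_K[1/N])=\omega(K)$ is not the base change of a $\Q(q)$-algebra.
\end{thm}

\begin{proof}
Let $K^{\mathrm{cyc}}=K\Q^{\mathrm{ab}}$. We'll use a theorem of Dvornicich and Zannier \cite[Corollary~1]{DZ07}: if $f\in K^{\mathrm{cyc}}[t,Y]$ has positive degree in $Y$ and $f(t^n,Y)$ is irreducible for all $n\geqslant1$, then $f(\zeta,Y)$ is irreducible over $K^{\mathrm{cyc}}$ for almost all roots of unity $\zeta$.

Let $y\in\omega(K)\subseteq K((h))$ be algebraic over $\Q(q)$, with irreducible equation $f(q,y)=0$. Write $y=x/g$ with $x\in M(K)$ and $0\neq g\in\Hh_N$. By Proposition~\ref{prop:patching}(b), each $x_m/g_m$ satisfies the same equation. So $f(\zeta_m,Y)$ has a root in $K^{\mathrm{cyc}}$ for almost all good $m$. Choose $n$ such that $f(t^n,Y)$ has as many irreducible factors over $K^{\mathrm{cyc}}$ as possible. The quoted theorem applies to each factor, so one of them is linear in $Y$. Thus one root of $f(q,Y)$ lies in $\Qbar(q^{1/n})$. This field is Galois over $\Q(q)$, so it contains all roots. We view it inside $\Qbar((h))$ via $q^{1/n}=e^{h/n}$.

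Suppose now that $\omega(K)$ descends to $\Q(q)$. Then it has a basis of such elements $y$. The entries of the corresponding period matrix $P$ are $K$-linear combinations of their $\Delta$-conjugates. So they lie in $\Qbar(q^{1/n})$ for some $n$. Since $\Q$ is algebraically closed in $F$, the ring $\Kk(P)\otimes_\Q\Qbar$ is a field. By Theorem~\ref{thm:main} and Example~\ref{exm:Artin}, it is Galois over $\Kk\otimes_\Q\Qbar$ with group $[\Delta,\Delta]$. But it is contained in the cyclic extension obtained by adjoining $q^{1/n}$. This is a contradiction.
\end{proof}

\end{document}
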